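\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\title{From tropical varieties to special Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every tropical variety in $\R^n$, of any dimension $1\le m\le n-1$ and with arbitrary weights and singularities, is up to a constant multiple the tropical limit of immersed special Lagrangians in the Euclidean $T^*T^n$. Both the supports and the multiplicities converge. This extends a theorem of Chiu, Li and Lin on locally planar tropical curves.
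\end{abstract}

\section{Introduction}

A Lagrangian in a Calabi--Yau manifold $(X,\omega,\Omega)$ is \emph{special of phase $\hat\theta$} if $\operatorname{Im}(e^{-i\hat\theta}\Omega)$ vanishes on it. It is then calibrated \cite{HL}. When $X$ carries an SYZ torus fibration \cite{SYZ}, one expects large special Lagrangians to project to thickened tropical varieties in the base. We study this in the flat model
\[
X=T^*T^n=\C^n/\Lambda,\qquad z=\theta+i\mu,\qquad \omega=\sum d\theta_j\wedge d\mu_j,\qquad \Omega=\bigwedge dz_j ,
\]
where $\Lambda\subset\R^n$ is any lattice. The fibration is $\pi=\mu:X\to\R^n$, and the dual lattice $\Lambda^*$ is the integral structure on the base.

Chiu, Li and Lin \cite{CLL} proved that a tropical curve with unit weights, whose edges at each vertex span a plane, is a Hausdorff limit of the rescaled projections of special Lagrangians. They raised the question of tropical varieties of dimension $2\le m\le n-1$. We treat all tropical varieties. For a face $\sigma$, let $T_\sigma\subset T^n$ be the subtorus orthogonal to $\sigma$.

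\begin{thm}\label{thm:main}
Let $1\le m\le n-1$ and $\hat\theta\in(0,\pi)$. Let $\Gamma\subset\R^n$ be any tropical variety of dimension $m$, with weights $w_\sigma$. There is an integer $k\ge1$, and for all sufficiently large $T$ a smooth, properly immersed special Lagrangian $L_T\to X$ of phase $\hat\theta$, with the following properties as $T\to\infty$. Put $\pi_T=\pi/T$.
\begin{enumerate}
\item The projections converge to $\Gamma$:
\[
\sup_{y\in\pi_T(L_T)}\frac{\dist(y,\Gamma)}{1+|y|}\to0,\qquad \sup_{y\in\Gamma}\dist(y,\pi_T(L_T))\to0 .
\]
\item The multiplicities converge to $kw_\sigma$. That is,
\[
T^{-m}(\pi_T)_*\vol_{L_T}\rightharpoonup\frac{k}{\sin^m(\hat\theta/m)}\sum_\sigma w_\sigma\vol(T_\sigma)\,\mathcal H^m|_\sigma ,
\]
and $\int_{L_T}\alpha\wedge\pi_T^*\varphi\to k\sum_\sigma w_\sigma\int_{T_\sigma\times\sigma}\alpha\wedge\varphi$ for every constant $(n-m)$-form $\alpha$ on $T^n$ and every compactly supported $m$-form $\varphi$ on $\R^n$.
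\item $\vol(L_T\cap\{|\mu|\le S\})\le CS^m$ for all $S\ge T$, with $C$ independent of $T$.
\end{enumerate}
If $m=1$, then $L_T$ is asymptotically cylindrical, and the Hausdorff distance between $\pi_T(L_T)$ and $\Gamma$ is $O(1/T)$.
\end{thm}

Here $L_T$ is oriented by the calibration, and $T_\sigma\times\sigma$ by the identification of its tangent space with $\R^n$. For $m\ge2$, convergence of supports alone would say little, since $\Gamma$ can be filled up with curves. The substance is in (2). We assume neither smoothness nor algebraic realizability of $\Gamma$.

Without the special condition, Lagrangian lifts were constructed by Matessi \cite{Matessi} for hypersurfaces, by Mikhalkin \cite{Mikhalkin} for curves, and by Sheridan--Smith \cite{SS} for arbitrary $1$-cycles; see also Hicks \cite{Hicks}. Li \cite{Lipants} constructed a special Lagrangian over the standard tropical hyperplane. In the converse direction, he showed in \cite{Licompact} that special Lagrangians of phase $-\pi/2$ with a linear volume bound subconverge to locally finite balanced graphs. The case $m=1$ of Thm.~\ref{thm:main} shows that a multiple of every finite one occurs.

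\begin{rmk}
One would like to have $k=1$, embedded $L_T$, and Hausdorff convergence on all of $\R^n$ for every $m$. We do not prove this. The multiple is used to resolve non-planar vertices and to kill finite bordism obstructions. In particular, for the curves of \cite{CLL} their construction gives the better value $k=1$. Our $L_T$ need not be connected, and for $m\ge2$ it may have infinite topological type.
\end{rmk}

The proof uses no special Lagrangian models for strata of codimension at least two. Section~\ref{sec:local} contains the local models that we do use, and a resolution of any vertex into trivalent ones which keeps its rays fixed. In Section~\ref{sec:cyl} we glue along cylinders, following \cite{CLL}. This settles $m=1$, and supplies special Lagrangians over curves near $\Gamma$, which we call \emph{drains}. In Section~\ref{sec:approx} we lift $\Gamma$ to a graded Lagrangian by the $h$-principle, and then make its phase almost constant by attaching drains. In Section~\ref{sec:perturb} we attach further drains by Lawlor necks. These carry the remaining error to infinity, so the equation can be solved exactly. There are $o(T^{m-1})$ drains over a ball of radius $T$, so they disappear in the limit.

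Several ideas are borrowed. Bordism obstructions for Lagrangian immersions go back to Eliashberg \cite{El}, and were applied to special Lagrangian singularities by Haskins--Pacini \cite{HP}. Gluing of Lawlor necks is treated by Joyce \cite{Joyce}, and necks act as point sources in Kapouleas' doubling constructions \cite{Kap}.

\section{Local models}\label{sec:local}

All Lagrangians are proper immersions of smooth manifolds without boundary. A \emph{grading} is a real-valued lift of the phase, and $\vartheta$ denotes the grading minus $\hat\theta$. If the phase is close to $\hat\theta$ modulo $\pi$, we use the lift for which $\vartheta$ is small. ``Special'' refers to the phase $\hat\theta$ unless another is named. We write $\Delta=\Div\circ\,d$. Passing from a Lagrangian plane to the graph of $du$ adds to the phase the sum of the arctangents of the eigenvalues of $\nabla^2u$.

\subsection{Tropical varieties}

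\begin{Def}
A \emph{tropical $m$-cycle} is a finite polyhedral complex of pure dimension $m$, with nonzero integer weights $w_\sigma$ on its $m$-faces, satisfying two conditions. Each face $\tau$ is parallel to a subspace $V_\tau$ spanned by vectors of $\Lambda^*$. At each $(m-1)$-face $\tau$ we have $\sum_{\sigma\supset\tau}w_\sigma f_\sigma=0$, where $f_\sigma$ is the primitive generator of $\sigma$ in $\Lambda^*/(\Lambda^*\cap V_\tau)$. It is a \emph{tropical variety} if all weights are positive.
\end{Def}

After subdividing, no face contains a line. A \emph{network} is a finite graph, with unbounded legs allowed, mapped affinely to $\R^n$. Each oriented edge carries a nonzero \emph{tension} in $\Lambda^*_\Q$ pointing along it. Reversing the edge changes the sign of the tension, and the outgoing tensions at each vertex sum to zero. A tropical curve is a network, whose tensions are the weighted primitive directions.

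\begin{lem}\label{lem:resolve}
Let $a_1,\dots,a_r\in\Lambda^*_\Q$ be nonzero with sum zero. There is a network with rational vertices of valence at most three, whose legs are the rays $[1,\infty)a_j$ with tensions $a_j$.
\end{lem}

\begin{proof}
We use electrical circuits; compare \cite{CIM,LP}. A circuit with boundary nodes $1,\dots,r$ has a response matrix $\mathcal R$, taking boundary potentials to boundary currents, and effective conductances $c_{ij}=-\mathcal R_{ij}$ for $i\ne j$. We claim that any positive rational $c_{ij}=c_{ji}$ come from a circuit with positive rational conductances, whose boundary nodes have degree one and whose other nodes have degree at most three.

For $r=2$ take one edge. For $r\ge3$, join each node $j<r$ to a new node $j'$ by an edge of small rational resistance $\varepsilon$. It remains to realize, on $1',\dots,(r-1)',r$, the matrix $\mathcal R(1-\varepsilon E\mathcal R)^{-1}$, where $E$ projects onto the first $r-1$ coordinates. Its effective conductances $c'_{ij}$ are still positive and rational. Take a path $r,q_1,\dots,q_{r-1}$ with edges of small rational resistance $\varepsilon'$. Join $q_j$ to $j'$ with conductance $c'_{jr}/v_j$, where
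\[
v_j=1-\varepsilon'\sum_{i\le j}\ \sum_{i\le l<r}c'_{lr}.
\]
Potential $1$ at $r$ and $0$ at all $j'$ induces potential $v_j$ at $q_j$. So this tree has effective conductance $c'_{jr}$ between $r$ and $j'$. Between $i'$ and $j'$ it has effective conductance $O(\varepsilon')$. The missing conductances between $1',\dots,(r-1)'$ are thus positive and rational, and we add a circuit realizing them by induction. This proves the claim.

Now take $c_{ij}=1/r$, place node $j$ at $a_j$, and extend harmonically to the other nodes. Give each edge the tension equal to its conductance times its displacement, and delete edges of zero tension. Interior nodes are balanced. The tension at node $j$ is $\sum_i(a_i-a_j)/r=-a_j$, which the leg balances.
\end{proof}

\subsection{Face model}

When lifting an object of dimension $m$, we put $\phi=\hat\theta/m$ and use the symplectic coordinates $(\theta',\mu)$, where $\theta'=\theta-\mu\cot\phi$. For a rational subspace $V$, let $T_V$ be the subtorus tangent to $V^\perp$. The flat Lagrangian
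\[
\{\theta'\in T_V,\ \mu\in x+V\}
\]
has tangent plane $V^\perp\oplus e^{i\phi}V$ and phase $\phi\dim V$. Fix a sufficiently divisible integer $N$. Multiplication $[N]:X\to X$ is a covering which preserves phases. A \emph{standard sheet} is the flat Lagrangian above, parametrized by the covering $[N]:T_V\to T_V$. If $\dim V=1$ we call it a \emph{standard cylinder}.

A \emph{framing} of a Lagrangian $L$ is a homotopy from its stable Gauss map $L\to U/O$ to the constant map given by the real plane. It determines a grading, an orientation and a stable trivialization of $TL$. A standard sheet has the \emph{standard framing} $V^\perp\oplus e^{is}V$, with $s$ running from $\phi$ to $0$.

\subsection{Vertex model}

\begin{lem}\label{lem:pants}
Let $a_1,a_2,a_3\in2\Lambda^*$ have sum zero and span a plane $W$. Let $w_j$ be the lattice length of $a_j$, and suppose $2w_j\mid N$. There is a connected special Lagrangian $Y$ of phase $\phi$ with $w_j$ ends along each ray $\R_+a_j$ and no others. Each end is the graph of $du$ over the standard cylinder, where $u$ decays exponentially with all derivatives. Moreover:
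\begin{enumerate}
\item $\mu\cdot d\theta'|_Y=dh$, with $h\to0$ along every end;
\item $\int_Yd\theta'_1\wedge\dots\wedge d\theta'_n=0$;
\item $Y$ has a framing which is standard at infinity on every end.
\end{enumerate}
These three properties persist if the potentials $u$ are cut off.
\end{lem}

\begin{proof}
Let $I$ be the rotation of $W$ by a right angle with $\langle Ia_2,a_1\rangle<0$. The functions
\[
z^a=\exp2\pi\big(\langle Ia,\mu\rangle/\sin\phi+i\langle a,\theta'\rangle\big),\qquad a\in\Lambda^*\cap W,
\]
identify $(T^n/T_W)\times W$ with $(\C^*)^2$. By hyperk\"ahler rotation, the preimage in $T^n\times W$ of a holomorphic curve is special of phase $\phi$ \cite[\S2.3]{CLL}. Take the curve $\mathcal C=\{1+x+y=0\}$, where $x=z^{a_1}$ and $y=z^{a_1+a_2}$. Its preimage is exponentially asymptotic to the sets $\{\langle a_j,\theta'\rangle\in\frac12+\Z\}\times\R_+a_j$. The $j$-th set has $w_j$ components, and $[N]$ maps each of them to a standard cylinder. Let $Y$ be the preimage of $\mathcal C$ composed with $[N]$.

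The form $\mu\cdot d\theta'$ is a multiple of $\log|x|\,d\arg y-\log|y|\,d\arg x$. Up to sign, this is the differential of the Bloch--Wigner dilogarithm of $-x$, which vanishes at $0,1,\infty$. This gives (1). Complex conjugation reverses the orientation of $\mathcal C$ and preserves $d\arg x\wedge d\arg y$. This gives (2).

The Gauss map factors through a map from the compactified curve to the $2$-sphere of special planes in $W\otimes\C$. This map has degree $\pm\det(a_1,a_2)$, computed in $\Lambda^*\cap W$, which is even. Since $\pi_2(U/O)=\Z/2$, its graded lift to the universal cover of $U/O$ is null-homotopic. All ends have grading $\phi$, and the cover is simply connected. So the null-homotopy can be chosen standard at the finitely many punctures, which gives (3). Cutting off is an exact isotopy that decays at infinity, so it preserves (1)--(3).
\end{proof}

\subsection{Necks and discs}

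Let $n\ge3$, and let $P$ be a special plane. A \emph{partner of $P$ of sign $\pm$} is a plane $Q=e^{\pm i\Phi}P$, where $\Phi$ is a positive definite symmetric operator on $P$ with trace $\pi$. It is a \emph{$\kappa$-partner} if $\Phi\ge\kappa$. Partners are special, and being a partner is an open condition on pairs of special planes.

Lawlor \cite{Lawlor} constructed an explicit special Lagrangian $\mathcal L\cong S^{n-1}\times\R$ in $\C^n\setminus\{0\}$ asymptotic to $P\cup Q$; see also \cite[\S3]{IJO}. After a dilation, its ends are graphs over $P$ and $Q$ with the respective potentials
\begin{equation}\label{eq:lawlor}
\mp r^{2-n}+O(r^{1-n}),\qquad \pm r^{2-n}+O(r^{1-n}).
\end{equation}
The estimates hold with all derivatives, uniformly over $\kappa$-partners. Differentiating the family of dilations gives a harmonic function $H$ on $\mathcal L$ with
\begin{equation}\label{eq:H}
H=r^{2-n}+O(r^{1-n})\ \text{ over }P,\qquad H=\text{const}-r^{2-n}+O(r^{1-n})\ \text{ over }Q.
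\end{equation}

The next lemma is an instance of Gromov's local flexibility; compare \cite{BH}.

\begin{lem}\label{lem:disc}
Let $P_0,P_1$ be graded Lagrangian planes whose phases differ by at most $\Theta$, and let $\epsilon>0$. We can modify $P_0$ inside the unit ball so that it contains a disc of $P_1$ centred at $0$, and so that its phase stays within $\epsilon$ of the interval between the two phases. The radius of the disc and all derivatives of the modification are controlled by $\epsilon$ and $\Theta$.
\end{lem}

\begin{proof}
Join $P_0$ to $P_1$ by a path of graded planes of bounded length along which the phase is monotone. Divide it into short steps. In each step the next plane is the graph of $dq$ over the current one, for a small quadratic form $q$. Replace the current flat disc by the graph of $d(\chi q)$, where $\chi$ is a cutoff at the scale of that disc. This changes the phase by $O(|q|)$ and leaves a smaller flat disc in the next plane.
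\end{proof}

\section{Gluing along cylinders}\label{sec:cyl}

\subsection{Pieces and drains}

We describe Lagrangians near a given $L$ as graphs of closed $1$-forms $\beta$, in the Weinstein chart whose fibres are the affine normal planes of $L$. Where $L$ is presented as a graph over a flat Lagrangian, we use the normal planes of the latter instead, so that potentials add. We interpolate between the two choices. The function $\vartheta$ of the graph of $\beta$ is
\begin{equation}\label{eq:expand}
\vartheta+\Div\beta+E\beta+\mathcal Q(\beta).
\end{equation}
Here $E\beta$ is the derivative of $\vartheta$ along the tangential part of the displacement, so $|E\beta|\le C|\nabla\vartheta||\beta|$. If $L$ has bounded geometry at scale $\varrho$, then $\mathcal Q$ is a smooth function of $(\beta/\varrho,\nabla\beta)$ vanishing to second order, with uniform bounds. In the flat charts $\mathcal Q$ depends only on the flat derivative $\nabla\beta$.

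A \emph{piece} is a connected special Lagrangian consisting of a compact core and finitely many ends. Each end must be a graph, with exponentially decaying potential, over a finite cover of a translated face model with $\dim V=1$ and $\phi=\hat\theta$. A \emph{pattern} is a finite list of pieces with a pairing of some of their ends. A \emph{configuration} consists of translates of these pieces such that paired ends run towards each other along the same immersed cylinder. The stretch of cylinder between the two cores is an \emph{edge}.

If all edges have length at least $10\ell_0$, we cut off all potentials at distance $\ell_0$ from the cores and obtain a \emph{preglued} Lagrangian $A'$. Let $t$ be the distance to the cores. Choose $\nu>0$ with $2\nu$ smaller than the decay rates of the ends and the positive indicial roots of the cylinders. Fix $\alpha\in(0,1)$, and put
\begin{equation}\label{eq:cylnorm}
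\norm f=\sup e^{\nu t}|f|_{C^{0,\alpha}},\qquad \norm\beta=\sup\big(|\beta|+e^{\nu t}|\nabla\beta|_{C^{0,\alpha}}\big),
\end{equation}
using local H\"older norms, and the flat derivative on the cylinders. Then $\norm\vartheta\le Ce^{-\nu\ell_0}$ on $A'$.

The following is a variant of the gluing theorem of \cite[\S4]{CLL}. We let the error flow out along the unpaired ends, so no relation between the edge lengths is needed.

\begin{prop}\label{prop:glue}
Fix a pattern and take $\ell_0$ large. For any configuration with edge lengths at least $10\ell_0$, there is a special Lagrangian $A$ which is the graph over $A'$ of a closed form of norm $O(e^{-\nu\ell_0})$. Its components are pieces. On $A$, the operator $\Div$ has a right inverse with values in closed forms that are exact on each cylinder. Its norm is bounded independently of the edge lengths.
\end{prop}

\begin{proof}
Each component of $A'$ has an unpaired end. Otherwise it would be a closed Lagrangian with phase near $\hat\theta$, which is impossible because the periods of $\Omega$ are real.

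Given $f$, split it at the midpoints of the edges as $\sum f_v$, with one term for each piece. Using a spanning tree and an unpaired end, choose slopes $b_e=O(\norm f)$ on the oriented edges and ends, so that the total outward flux of the forms $b_e\,ds$ at $v$ is $\int f_v$. Here $s$ is the axial coordinate. By Lockhart--McOwen theory (\cite{LM}, \cite[\S4.1]{CLL}), on the cut-off piece $v$ we can solve $\Delta u_v=f_v$ with
\[
u_v=b_es+\text{const}+O(e^{-\nu s}\norm f)
\]
on each end. Use $du_v$ near the core $v$. On an edge of length $l$, use $b_e\,ds$ plus the differentials of the two decaying remainders, each cut off at distance $3l/4$ from its own core. This gives a closed form $\beta$ with $\norm\beta\le C\norm f$ and $\norm{\Div\beta-f}\le Ce^{-\nu\ell_0}\norm f$. A Neumann series gives a bounded right inverse on $A'$.

In these norms $E$ is small and $\mathcal Q$ is quadratic. So the contraction principle produces a zero $\beta$ of \eqref{eq:expand}, and the same argument works with more derivatives. On an unpaired end, $\beta$ is a multiple of $ds$ plus an exponentially decaying exact form, and $ds$ acts by a translation. Finally, $\Div$ on $A$ is a small perturbation of $\Div$ on $A'$, so the right inverse persists.
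\end{proof}

A \emph{drain} is a component of such an $A$, for a fixed large $\ell_0$, with a marked point in one of its cores.

\subsection{From tropical curves to special Lagrangians}

Consider a network with vertices of valence at most three and tensions in $2\Lambda^*$. Over each edge put as many standard cylinders as the lattice length of its tension. At each vertex whose tensions span a plane, put the model of Lemma~\ref{lem:pants}. At any other vertex the tensions are collinear, so the numbers of cylinders on the two sides agree and we let them run through. If the edges are long, this is a configuration, which we call the \emph{lift} of the network. Complete flat cylinders count as pieces.

\begin{proof}[Proof of Thm.~\ref{thm:main} for $m=1$]
At each vertex of $T\Gamma$ insert the network of Lemma~\ref{lem:resolve}, dilated by a large fixed $\ell$. Its legs lie exactly on the edges of $T\Gamma$, so for $T\gg\ell$ we obtain a network with long edges. Multiply the tensions by an integer $k_1$ so that they lie in $2\Lambda^*$, lift, and apply Prop.~\ref{prop:glue}. The projection of the result is within bounded Hausdorff distance of $T\Gamma$. Over an edge $\sigma$, its tangent planes and volume form differ from those of $k_1w_\sigma$ standard cylinders by $O(e^{-\nu t})$. All assertions follow, with $k=k_1N^{n-1}$.
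\end{proof}

\subsection{Drains along a tropical variety}

From now on $m\ge2$, so $n\ge3$. Put
\[
\mathcal N_\eta=\{y:\dist(y,T\Gamma)\le\eta(T+|y|)\}.
\]

\begin{lem}\label{lem:route}
There is $C_0=C_0(\Gamma)$ with the following property. Given a small $\eta>0$ and a piece $A_0$ with a marked point, there are finitely many patterns such that, for large $T$ and every $x\in\pi^{-1}(\mathcal N_\eta)$, one of them has a configuration satisfying:
\begin{enumerate}
\item it contains a translated finite cover of $A_0$ with the marked point at $x$;
\item its edges have length at least $T/C_\eta$;
\item its projection lies in $\mathcal N_{C_0\eta}\cap\{y:T+|y|\ge(T+|\pi(x)|)/C_0\}$.
\end{enumerate}
Its volume over any ball of radius $S\ge1$ is at most $C_\eta S$.
\end{lem}

\begin{proof}
Put $R=T+|\pi(x)|$. Fix finitely many generic rational subspaces $W$ of codimension $m-1$, such that every $y$ satisfies $\dist(y,W)\ge|y|/C$ for one of them. The Hausdorff distance between $s\Gamma$ and $s'\Gamma$ is at most $C|s-s'|$. Hence we can choose $s\in(0,1]$ and a generic $y_0\in s\Gamma$, from a finite list depending on $\eta$, with $(s,y_0)$ within $C\eta$ of $(T/R,\pi(x)/R)$. The transverse intersection $(y_0+W)\cap s\Gamma$ is a tropical curve \cite[\S3.6]{MS}. Let $\gamma$ be its component through $y_0$, with $y_0$ regarded as a vertex. For a suitable $W$ we have $s+|y|\ge1/C$ on $\gamma$.

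Let $f\in\Lambda^*$ be the direction of an end of $A_0$. Move the vertices of $\gamma$ slightly to rational points, keeping all edge directions. This is possible because the constraints are rational linear equations. Each bounded edge then has tension $c_e$ times its displacement, with $c_e\in\Q_{>0}$. For a small rational $\varepsilon>0$, add a leg of tension $-\varepsilon f$ at $y_0$, and add $\varepsilon f$ to the tension of one old leg. Keep the $c_e$ fixed, and restore the balancing condition by moving the vertices. This is a Laplace equation on a connected graph, whose source has sum zero, so it has a rational solution of size $O(\varepsilon)$. Now resolve all vertices by small copies of the networks of Lemma~\ref{lem:resolve}, and clear denominators. We get a network $\gamma_f$ that can be lifted. It has a leg of direction $-f$ starting within $\eta$ of $y_0$, and every other point $y$ of it is within $\eta(1+|y|)$ of $\gamma$.

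For sufficiently divisible $N$, a finite cover of $A_0$ has all its ends asymptotic to translates of standard cylinders. Indeed, take a component of its pullback by $[N]$, and compose with $[N]$. Place this cover with the marked point at $x$. For each of its ends, with direction $f$, take a lift of $R\gamma_f$. Translate the lift so that the new leg lies on the asymptotic cylinder of that end and starts at distance $\eta R$ from $x$. After taking several copies of the cover and of the lifts, the numbers of cylinders match and we can pair them. Up to bounded errors, we have displaced $R\gamma_f$ by $O(\eta R)$, which gives (3). The other assertions hold because there are finitely many patterns.
\end{proof}

\section{Approximate special Lagrangian}\label{sec:approx}

\subsection{Resolving the codimension one faces}

Call a face of a tropical $m$-cycle \emph{good} in two cases: it is an $m$-face of positive weight, or it is an $(m-1)$-face whose star is a sum of lines and planar trivalent fans with positive even weights. All other faces are \emph{bad}.

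\begin{lem}\label{lem:modify}
There is an integer $k_1\ge1$, and for $\ell/T$ small a tropical $m$-cycle $\Gamma'$, with the following properties.
\begin{enumerate}
\item $\Gamma'=k_1T\Gamma$ outside the $C\ell$-neighbourhood of the $(m-1)$-skeleton of $T\Gamma$.
\item Every bad face of dimension $m$ or $m-1$ lies within $C\ell$ of the $(m-2)$-skeleton of $T\Gamma$.
\item The combinatorial type, face directions and weights of $\Gamma'$ are independent of $\ell$ and $T$. Disjoint faces are at distance at least $\ell/C$.
\end{enumerate}
\end{lem}

\begin{proof}
We allow rational weights, and clear denominators at the end so that all weights that occur are even. For an $(m-1)$-face $\tau$, choose a complement $W$ of $V_\tau$ which splits the lattice, and view the star of $\tau$ as a fan in $W$. Let $Z_\tau$ be the network of Lemma~\ref{lem:resolve} minus this fan. It is a compactly supported $1$-cycle with rational vertices. Denote its oriented edges by $e$ and their signed tensions by $a_e$.

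We first construct a $2$-cycle $\tilde Z_\tau\subset W\times[0,\infty)$ which equals $Z_\tau\times\R$ above height one. Record the weight of an oriented $2$-cell as a rational bivector tangent to it, so that balancing means vanishing of the boundary. For each $e$, with a rational point $x_e\in e$, take three cells:
\begin{itemize}
\item the cone from $(0,0)$ over $e\times\{1\}$, with bivector $(x_e,1)\wedge a_e$;
\item the strip $e\times[1,\infty)$, with bivector $(0,1)\wedge a_e$;
\item the cone from $(0,1)$ over $e\times\{1\}$, with bivector $-(x_e,0)\wedge a_e$.
\end{itemize}
Orient each by the outward direction followed by $e$. The boundaries along $e\times\{1\}$ cancel. The remaining ones cancel because $Z_\tau$ is balanced.

Let $T\tau=\{l_1\ge0,\dots,l_p\ge0\}$ in its affine span, where the $l_i$ are affine with fixed integral slopes. Put $s_\tau=\max(0,\min(2\ell,l_1,\dots,l_p))$. On $\ell\tilde Z_\tau\times\operatorname{aff}(T\tau)$ take the divisor of $\max(s,s_\tau)$, where $s$ is the height. Push it forward to $W\times\operatorname{aff}(T\tau)=\R^n$. Divisors and pushforwards of tropical cycles are tropical cycles \cite{AR}. The resulting $m$-cycle is supported within $C\ell$ of $T\tau$. Over the interior of $\{s_\tau=2\ell\}$ it equals $\ell Z_\tau\times T\tau$.

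Add these cycles to $T\Gamma$, for all $\tau$. Away from the $(m-2)$-skeleton, this replaces the star of $\tau$ by a network of valence at most three. This proves (1) and (2). All cells are cut out by finitely many hyperplanes with fixed normals and with constants linear in $(T,\ell)$. Give $\Gamma'$ the polyhedral structure of this arrangement. For small $\ell/T$ its type is constant. The gap between two disjoint faces is bounded below by a positive linear function of $(T,\ell)$, which proves (3).
\end{proof}

\subsection{A graded lift}

Put $X_\tau=\{\theta'\in T_\tau,\ \mu\in V_\tau^\perp\}$, where $T_\tau=T_{V_\tau}$. For a Lagrangian $L_\tau\to X_\tau$, let $\tau\times L_\tau$ be the Lagrangian obtained by adding the points of $\operatorname{aff}(\tau)$ to $\mu$. Metrically it is the product of $L_\tau$ with $e^{i\phi}V_\tau$. It inherits a framing from $L_\tau$. If the origin is placed on $\operatorname{aff}(\tau)$, it also inherits a primitive of $\mu\cdot d\theta'$.

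\begin{prop}\label{prop:lift}
There is an integer $k_2\ge1$ such that, for every $\ell_0\ge1$, all sufficiently large $\ell$, and $T\gg\ell$, there is a graded Lagrangian $M_0$ within bounded distance of $\Gamma'$ with the following structure. It has a \emph{bad part} lying over a bounded neighbourhood of the bad faces. Elsewhere it consists of $k_2w_\sigma$ standard sheets over each $m$-face $\sigma$ of $\Gamma'$. Along each good $(m-1)$-face $\tau$ these sheets either continue flatly, or are joined by products $\tau\times Y$, with $Y$ as in Lemma~\ref{lem:pants} cut off at distance $\ell_0$. The bounds on these distances, on the grading and on the geometry of $M_0$ are independent of $\ell$ and $T$.
\end{prop}

In particular, $\vartheta=O(e^{-\nu\ell_0})$ with all derivatives outside the bad part, for some $\nu>0$.

\begin{proof}
By downward induction on $\dim\tau$, we construct framed Lagrangians $L_\tau\to X_\tau$ with primitives $h_\tau$ of $\mu\cdot d\theta'$, and radii $1=R_m\ll\dots\ll R_0$. Let $U_\tau$ be the set of points within $2R_{\dim\tau}$ of $\tau$ and at distance more than $R_j$ from the $j$-skeleton for each $j<\dim\tau$. We impose two conditions.
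\begin{enumerate}
\item[(a)] Outside the ball of radius $R_{\dim\tau}$, the Lagrangian $L_\tau$ lies over the sets $U_{\tau'}$, $\tau'\supsetneq\tau$, formed in the star of $\tau$. Over $U_{\tau'}$ it equals $\tau'\times L_{\tau'}$, together with its framing and primitive.
\item[(b)] If $\dim\tau<m$, then $I_\tau=0$. Here $I_\tau$ is the integral over $L_\tau$ of the pullback by $\theta'$ of the unit volume form of $T_\tau$. The integrand has compact support by (a).
\end{enumerate}
For intersecting polyhedra, Hoffman's inequality gives
\begin{equation}\label{eq:hoffman}
\dist(y,\tau\cap\tau')\le C\big(\dist(y,\tau)+\dist(y,\tau')\big),
\end{equation}
with $C$ depending only on their normals. So if the radii grow fast enough, $U_\tau$ and $U_{\tau'}$ meet only when one face contains the other. Therefore, once (a) holds for the larger faces, it consistently defines $L_\tau$ outside a large ball. It remains to fill in the ball.

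For an $m$-face $\sigma$, take $|w_\sigma|$ copies of $[N]:T_\sigma\to T_\sigma$ with $h_\sigma=0$. Use the standard framing if $w_\sigma>0$, and a framing of the opposite orientation if $w_\sigma<0$. For a good $(m-1)$-face, take the union of standard cylinders and cut-off vertex models given by the decomposition of its star. Lemma~\ref{lem:pants}, applied in $X_\tau$, gives (a) and (b).

Let $\tau$ be any other face, and put $n'=n-\dim\tau$. Slicing at a large regular value of $|\mu|$ gives a closed stably framed $(n'-1)$-manifold $\Sigma$ with a map $\theta':\Sigma\to T_\tau$. We claim that it is null-homologous. Let $\xi$ be a constant $(n'-1)$-form on $T_\tau$. Over $U_{\tau'}$ the map $\theta'$ factors through $L_{\tau'}$, so $\xi$ pulls back to zero there unless $\dim\tau'=\dim\tau+1$. Thus $\int_\Sigma\xi$ is a signed sum of the integrals $\int_{L_{\tau'}}\xi$ over such $\tau'$. If $\dim\tau=m-1$, the sum vanishes by balancing, since $[T_\sigma]$ is Poincar\'e dual to $f_\sigma$. If $\dim\tau<m-1$, each term vanishes by (b).

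By the Pontryagin--Thom theorem and Serre's finiteness theorem, the map $\Omega^{\rm fr}_{n'-1}(T_\tau)\to H_{n'-1}(T_\tau;\Z)$ has finite kernel. Replace everything constructed so far by a number of disjoint copies divisible by the order of this kernel. Then $\Sigma$ bounds a stably framed manifold $\Sigma'$ over $T_\tau$. Extend $\mu$ and the primitive arbitrarily over $\Sigma'$. The stable framing extends the trivialization of $T\Sigma'\otimes\C$ given by the immersion near $\Sigma$. It does so also unstably, because $U/U(n')$ is $2n'$-connected. We thus have a formal Legendrian immersion of $\Sigma'$ in $X_\tau\times\R$ which is genuine near the boundary. By the relative Gromov--Lees $h$-principle \cite[\S16.1]{EM}, such a formal immersion is homotopic, relative to a neighbourhood of the boundary, to a genuine Legendrian immersion. Its projection to $X_\tau$ is the required filling, and the homotopy supplies its framing. We choose $R_{\dim\tau}$ after all fillings in this dimension.

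It remains to arrange (b). Outside a compact set, $\theta'$ maps $L_\tau$ into the finitely many proper subtori $T_{\tau'}$. So it has locally constant degree on their complement, whose components are finite unions of rational polytopes. Hence $I_\tau$ is rational, with denominator depending only on the star of $\tau$. Take disjoint copies again, so that $I_\tau$ is an integer, and add copies of the zero section $T_\tau$ with the appropriate orientation.

The multipliers used depend only on the stars, so their product $k_2$ is independent of $\ell_0$. For $\ell\gg R_0$, Lemma~\ref{lem:modify}(3) and \eqref{eq:hoffman} show that the products $\tau\times L_\tau$ over the sets $U_\tau$ of $\Gamma'$ patch together. This defines $M_0$.
\end{proof}

Write $B_S=\{|\mu|\le S\}$. For $S\ge T$, the bad part has volume $O(S^{m-2})$ in $B_S$, with a constant depending on $\ell_0$ and $\ell$ but not on $T$.

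\subsection{Reducing the phase}

The phase on the bad part is bounded, but not small. Fix $\eta$, and apply Lemma~\ref{lem:route} with $A_0$ a flat cylinder. We call the components through $x$ of the resulting preglued Lagrangians, cut off at distance $\ell_0$, \emph{preglued drains}. Given a small $\epsilon>0$, take $\ell_0=C_\eta|\log\epsilon|$, so that $\norm\vartheta_{C^3}\le\epsilon/2$ on the preglued drains and outside the bad part of $M_0$.

\begin{prop}\label{prop:phase}
For large $T$ there is a graded Lagrangian $M$ with $|\vartheta|\le\epsilon$. It is obtained from $M_0$ by attaching preglued drains, and by modifications within bounded distance of the bad part and of the attaching points. For $S\ge T$, at most $C_{\eta,\epsilon,\ell}S^{m-2}$ drains meet $B_S$. The bounds on the geometry of $M$ and on the extent of the modifications are independent of $\ell$ and $T$.
\end{prop}

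\begin{proof}
Let $\Theta>\epsilon$ be an upper bound for $\vartheta$. We lower it by an amount depending only on $n$ and $\epsilon$, without creating new values below $-\epsilon/2$. Finitely many such steps, followed by the symmetric steps for the lower bound, prove the proposition. After each step we add the modified region to the bad part.

Choose a maximal $a$-separated subset $\{p_i\}$ of $\{\vartheta\ge\Theta-\epsilon/4\}$, which lies in the bad part. The small number $a$ will be chosen last, and we use it as the unit of length. Cutting off a local potential, we make the Lagrangian equal to its tangent plane $P_i$ on the ball of radius $1/4$ about $p_i$. This changes $\vartheta$ by $O(a)$.

Let $\psi$ be a radial function on $\R^n\setminus\{0\}$ which vanishes for $r\ge2$, with $\Delta\psi\le0$ everywhere and $\Delta\psi\le-1$ for $r\le3/2$. Then $\psi'>0$ for $r\le3/2$. Let $r_i$ be the distance to $p_i$. Let $\chi$ be a cutoff equal to $1$ on $[0,1/10]$ and to $0$ beyond $1/5$, and put
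\[
u=\sum_i\psi(r_i)\Big(1-\sum_{j\ne i}\chi(r_j)\Big).
\]
On $\{r_j\le1/5\}$, the terms with $i\ne j$ are bounded in $C^2$ in terms of $n$ and $\psi|_{[1/2,2]}$. Making $\Delta\psi$ sufficiently negative for $r\le1/5$, we get $\Delta u\le-1+O(a)$ wherever $1/20\le\min_ir_i\le1$.

Outside the balls $\{r_j<1/20\}$, take the graph of $\xi\,du$, with $\xi=\xi(n,\epsilon)\ll\epsilon$. Its phase is $\vartheta+\xi\Delta u+O(\xi^2)+O(a)$. For small $a$ this is at most $\Theta-\xi/2$, and it is positive wherever we have made a change.

On $1/20\le r_j\le1/10$ the graph has the form $\{\gamma(r)x:x\in P_j,\ |x|=1\}$, with $\gamma=r+i\xi\psi'(r)$. Any immersed curve $\gamma$ in $\C^*$ gives a Lagrangian of this form. Its phase is that of $P_j$ plus $\arg\zeta'$, where $\zeta=\gamma^n$. Our arc $\zeta$ lies in the first quadrant at height $O(\xi)$, with $-C\xi\le\arg\zeta'\le-\xi/2$. Continue it backwards along its tangent line, which passes above the origin, until it meets the ray $\arg\zeta=\pi-\epsilon/4$. Then follow this ray outwards, and round off the corners. Along the new curve, $-\epsilon/4\le\arg\zeta'\le-\xi/2$. We obtain a neck whose other end coincides, outside a small ball, with a graded plane $Q_j$ through $p_j$. On $Q_j$ we have $\vartheta=\vartheta(p_j)-\epsilon/4>0$.

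Take a preglued drain through $p_j$. It is flat near $p_j$. By Lemma~\ref{lem:disc} we can insert in it a disc of $Q_j$, keeping $-\epsilon/8\le\vartheta\le\Theta-\epsilon/8$ in the modified ball. The radius of the disc does not depend on $a$. So for small $a$ we can replace the centre of the disc by the neck.

This completes the step. The count of drains follows from the volume of the bad part and Lemma~\ref{lem:route}(3).
\end{proof}

\section{Perturbing to special Lagrangian}\label{sec:perturb}

The curvature of $M$ grows as $\epsilon\to0$, so the implicit function theorem does not apply to $M$ directly. The next theorem overcomes this. Its smallness threshold does not depend on the scale function $\lambda$.

\begin{thm}\label{thm:perturb}
Let $n\ge3$. Fix $\kappa>0$ and finitely many patterns with marked points. There are $c,\epsilon_0>0$ such that the following holds for $\epsilon<\epsilon_0$. Let $M$ be a Lagrangian with induced metric $g$, and let $\lambda:M\to(0,1]$ be smooth. Measure distances on $M$ in $\hat g=\lambda^{-2}g$, and assume:
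\begin{enumerate}
\item[(H1)] After rescaling by $\lambda(x)^{-1}$, the ball of radius $10$ about any $x\in M$ is a graph over $T_xM$ of $C^5$-norm at most $1/100$.
\item[(H2)] $\norm\vartheta_{C^3(\hat g)}\le\epsilon$ and $\norm{d\log\lambda}_{C^3(\hat g)}\le\epsilon$.
\item[(H3)] $M$ is the union of a \emph{core} and of disjoint \emph{flat regions}. Each flat region is a flat special Lagrangian, locally the metric product of a torus and a convex polyhedron $\Pi$, over which it fibres. We have $\partial\Pi\neq\emptyset$, and $\lambda$ is constant on the region.
\item[(H4)] $\mathcal Z$ is a $10$-separated subset of the core, and every point of the core is within $D=c|\log\epsilon|$ of $\mathcal Z$.
\item[(H5)] For each $p\in\mathcal Z$ there are drains $A_p^\pm$, of the given patterns, with marked point at $p$. Their tangent planes there are $\kappa$-partners of sign $\pm$ of the special plane $P_p=e^{-i\vartheta(p)/n}T_pM$. These drains form a locally finite family.
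\end{enumerate}
Then we can join each $A_p^\pm$ to $M$ by a neck near $p$, and perturb the result to a special Lagrangian $L$. The perturbation moves points by at most $1$, and changes volume elements by a factor $1+o(1)$ as $\epsilon\to0$. Outside the unit balls about $\mathcal Z$, it tilts the tangent planes of $M$ by at most $\epsilon^{1/2}$.
\end{thm}

Put
\[
\epsilon=\rho^{n+1},\qquad b=\frac1{10n},\qquad \delta=\frac b{10},\qquad r_j=\rho^{1-jb}\ \ (j=1,2,3),\qquad r_4=\rho^{\delta/2n}.
\]
Changing $\log\lambda$ by $O(\epsilon)$, we may assume that $\lambda$ is constant on the ball of radius $2$ about each $p\in\mathcal Z$. Near $p$ we use $\lambda(p)$ as the unit of length. In the proof, $C$ depends only on $n$, $\kappa$ and the patterns.

\subsection{Attaching the drains}

We first extend the right inverse of Prop.~\ref{prop:glue} to functions with a singularity $O(|x|^{s-n})$ at the marked point, for fixed $0<s<1$. Solve the Dirichlet problem on a fixed coordinate ball, cut off the solution, and apply Prop.~\ref{prop:glue} to the remainder. The resulting closed form has a local potential $O(|x|^{2-n+s})$. Taking $s=1/2$ and correcting a cutoff of $|x|^{2-n}$, we get a closed, divergence-free form $\gamma$ on the punctured drain. We normalize it so that its potential, in the unit $\lambda(p)$, is $r^{2-n}+O(r^{5/2-n})$. Outside the coordinate ball its norm \eqref{eq:cylnorm} is $O(\lambda(p)^n)$.

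Near $p$, write $M$ as a graph over $P_p$. Cut off the potential so that it vanishes for $|x|\le2r_3$ and is unchanged for $|x|\ge4r_3$. Choose points $p^+$ and $p^-=-p^+$ in $P_p$ with $|p^\pm|=r_2$, and put $r_\pm=|x-p^\pm|$. Over the flat disc, use the potential
\[
\rho^n\chi(|x|/r_3)\,\big(r_-^{2-n}-r_+^{2-n}\big),
\]
where $\chi=1$ on $[0,1]$ and $\chi=0$ beyond $2$. Let $\mathcal L^\pm$ be the Lawlor neck for $P_p$ and the tangent plane of $A_p^\pm$. On $r_1\le r_\pm\le2r_1$, interpolate with the potential of $p^\pm+\rho\mathcal L^\pm$, plus the appropriate constant. Translate $A_p^\pm$ so that its marked point is $p^\pm$, and take the graph of $\pm\rho^n\gamma$ over it. Interpolate this with the other end of the neck, again between the radii $r_1$ and $2r_1$. The leading terms match by \eqref{eq:lawlor}. Call the result $L'$.

We define a length scale $\varrho$ and a weight $\mathcal W$ on $L'$. Let $r$ be the distance, in the unit $\lambda(p)$, to the centre of the nearest neck, or on a drain to the centre of its own neck. On a flat region let $t$ be the $\hat g$-distance to $\partial\Pi$, and put $t=0$ on the core of $M$. On the drains, $t$ and $\nu$ are as in \eqref{eq:cylnorm}.
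\[
\begin{array}{l|c|c}
\text{region}&\varrho&\mathcal W\\ \hline
\text{unit ball about $p$, necks, coordinate balls of }A_p^\pm&\lambda(p)r&r^{\delta-n}\\
\text{rest of }M&\lambda(1+t)&(1+t)^{-3}\\
\text{rest of }A_p^\pm&1&\lambda(p)^{n-\delta}e^{-\nu t}
\end{array}
\]
These agree up to bounded factors where the regions meet. Let $|\cdot|_{0,\alpha}$ be the scale-invariant H\"older norm at scale $\varrho$, taken on the universal cover in flat regions. Put
\[
\norm f=\sup\mathcal W^{-1}|f|_{0,\alpha},\qquad \norm\beta=\sup\widetilde{\mathcal W}^{-1}\big(\varrho^{-1}|\beta|+|\nabla\beta|_{0,\alpha}\big).
\]
Here $\widetilde{\mathcal W}=(1+t)^{-2}$ in the second region, and $\widetilde{\mathcal W}=\mathcal W$ otherwise. In the third region we omit the factor $e^{\nu t}$ from the term $|\beta|$, as in \eqref{eq:cylnorm}.

\begin{lem}\label{lem:error}
On $L'$ we have $\norm\vartheta\le C\rho^{n+b-\delta}$, and the same bound holds with one more derivative.
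\end{lem}

\begin{proof}
Near $p$, apart from the original error $O(\epsilon)$, there are four contributions.
\begin{itemize}
\item Flattening $M$, and the curvature of the drains, give $O(\epsilon+r_3)$ on $r\le Cr_3$.
\item Cutting off $r_-^{2-n}-r_+^{2-n}$ gives $O(\rho^nr_2r_3^{-n-1})$ on $r\sim r_3$.
\item The interpolations give $O\big(\rho^nr_1^{-n}((r_1/r_2)^{n-1}+\rho/r_1+r_1^{1/2})\big)$ on $r\sim r_1$.
\item The nonlinear terms give $O(\rho^{2n}r^{-2n})$ on $r\ge r_1$.
\end{itemize}
Since $r_3^{n+1}\le\rho^{n+1/2}$, each is $O(\rho^{n+b}r^{-n})$. Also $r\ge\rho/C$ everywhere. On the rest of a drain the error is $O(\rho^{2n}\mathcal W)$. On the rest of $M$ it is $O(\epsilon)$, and it vanishes in the flat regions.
\end{proof}

\subsection{Linear analysis}

\begin{prop}\label{prop:inverse}
For a suitable $c$ and all small $\rho$, the operator $\Div$ on $L'$ has a right inverse $\mathcal P$ with values in closed $1$-forms, and $\norm{\mathcal P}\le\rho^{-2\delta}$.
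\end{prop}

The main step is an estimate on $M$ itself, with an absorbing term near the points $p^+$. We identify $M$ with $P_p$ near $p$ by the graph coordinates. Let $\hat\Delta$ be the Laplacian of $\hat g$, and put
\[
\mathcal V=\sum_p\chi(2r_+/r_4).
\]

\begin{lem}\label{lem:barrier}
If $|f|\le(1+t)^{-3}$ on $M$, then $(\hat\Delta-\mathcal V)v=f$ has a solution, linear in $f$, with $|v|+|dv|_{\hat g}\le CKr_4^{-n}$. Here $K=e^{CD}$.
\end{lem}

\begin{proof}
Let $s$ be the distance to the set of points $p^+$. The curvature of $\hat g$ is bounded, so $\hat\Delta s\le(n-1)/s+C_1$ as distributions. Define $\Psi_1$ by
\[
\Psi_1(0)=0,\qquad \Psi_1'(s)=s^{1-n}e^{-C_1s}J(s).
\]
Here $J=K(4s/r_4)^n$ for $s\le r_4/4$, and $J$ then decreases linearly to $0$ at $s=D+3$ and stays zero. We have $0\le\Psi_1\le CKr_4^{2-n}$ and
\[
\hat\Delta\Psi_1(s)\le s^{1-n}e^{-C_1s}J'(s).
\]
The right side is at most $CKr_4^{-n}$ on $\{s<r_4/4\}$, where $\mathcal V=1$, and is nonpositive elsewhere. With $K=e^{CD}$, it is below any prescribed negative constant on $\{r_4/4<s<D+3\}$.

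Choose a bounded nondecreasing function $\Psi_2$, vanishing near $0$, with $\Psi_2''(t)=-(1+t)^{-3}$ for $t\ge1$. The distance to the boundary of a convex polyhedron is concave, so $\hat\Delta\Psi_2(t)\le\Psi_2''(t)$. By (H4), $s<D+3$ wherever $t\le1$. Therefore
\[
\Psi=CKr_4^{-n}+\Psi_1(s)+\Psi_2(t)\qquad\text{satisfies}\qquad(\hat\Delta-\mathcal V)\Psi\le-(1+t)^{-3}.
\]
Solve the Dirichlet problem on an exhaustion of $M$. By the maximum principle the solutions are bounded by $\Psi$. For each of the positive and negative parts of $f$ they converge monotonically. The gradient bound follows from local elliptic estimates, since $0\le\mathcal V\le1$.
\end{proof}

We fix $c$ so that $K\le r_4^{-1/2}$. In particular $CKr_4^{-n}\le\rho^{-\delta}$ for small $\rho$.

\begin{proof}[Proof of Prop.~\ref{prop:inverse}]
Let $\norm f\le1$. We construct linearly a closed $\beta$ with $\norm\beta\le\frac12\rho^{-2\delta}$ and $\norm{\Div\beta-f}=o(1)$ as $\rho\to0$. A Neumann series then finishes the proof.

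Split $f$ by cutoffs at $r\sim r_1$ into parts supported on the necks, on the drains and on $M$. We solve on each model and transplant the solution to $L'$. The metric of $L'$ is within $O(\rho^b)$, in scale-invariant norms, of the metric of the neck on $r\le r_2/4$. It is equally close to the metric of $M$ or of the drain on $r\ge\rho^{1-b/2}$, with exponential decay along the cylinders. So the change of metric costs $O(\rho^{b-2\delta})$, and we ignore it below.

\emph{Necks.} On a minimal $n$-fold in $\C^n\setminus\{0\}$,
\[
\Delta|z|^{2-n+\delta}\le-\delta(n-2-\delta)|z|^{\delta-n}.
\]
Using this barrier, we solve on each neck with a potential $O(r^{2-n+\delta})$. Cut it off by a function of $\log r$ between $2r_1$ and $r_2/4$. The error has norm $O(1/|\log\rho|)$.

\emph{Drains.} Use the extended right inverse with $s=\delta$. The local potential is $O(r^{2-n+\delta})$. Cut it off logarithmically, so that it vanishes for $r\le\rho^{1-b/2}$ and is unchanged for $r\ge r_1$. The error is again $O(1/|\log\rho|)$.

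\emph{The part $f_M$ on $M$.} Solve the Dirichlet problem on the ball of radius $2$ about each $p$, and cut off outside the unit ball. This gives $u_1=O(r^{2-n+\delta})$ such that $f_M-\hat\Delta u_1$ vanishes on the unit balls and is $O((1+t)^{-3})$. We transplant $u_1$ by the same logarithmic cutoff as on the drains. Lemma~\ref{lem:barrier} gives $v$ with
\[
\hat\Delta v=f_M-\hat\Delta u_1+\mathcal Vv .
\]
To remove the last term, let $G_p$ be the radial function of $r_+$, supported in $r_+\le r_4$, whose Euclidean Laplacian is $\chi(2r_+/r_4)$ away from $p^+$. Near $p^+$ it is a constant multiple of $r_4^nr_+^{2-n}$ plus a quadratic function. For $r_+\ge\rho$ we have $\hat\Delta G_p=\chi(2r_+/r_4)+O(r_4^nr_+^{1-n})$. Put
\[
u_2=v-\sum_pv(p^+)G_p .
\]
Since $|v-v(p^+)|\le CKr_4^{1-n}$ for $r_+\le r_4$, on $\{r\ge r_1\}$ we get
\[
\norm{\hat\Delta(u_1+u_2)-f_M}\le CKr_4^{1-\delta}=o(1).
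\]
The $1$-form we use is $d(\lambda^2(u_1+u_2))$. By (H2), the variation of $\lambda$ contributes an error $O(\epsilon\rho^{-\delta})$.

It remains to continue $du_2$ across the necks. Near $p^+$ we have $u_2=q\,r_+^{2-n}+u_3$, with $|q|\le CK$ and $|du_3|\le C\rho^{-\delta}$. Near $p^-$ we have $|du_2|\le C(\rho^{-\delta}+Kr_2^{1-n})$. On $r\sim r_1$, interpolate $u_3$ near $p^+$, and $u_2$ near $p^-$, with their values at the centre. Continue their differentials by zero. The error has norm at most
\[
C(\rho^{-\delta}+Kr_2^{1-n})\,r_1^{n-1-\delta}\le C\rho^{b-2\delta}.
\]
Continue the singular term $q\,r_+^{2-n}$ through the neck as $q\rho^{2-n}H(\cdot/\rho)$, and then over the drain $A_p^+$ as the form $-q\gamma$. Interpolate on $r\sim r_1$ at both ends. By \eqref{eq:H} the leading terms match up to an additive constant, so the error is $O(K\rho^br^{-n})$. This has norm $O(K\rho^{b-\delta})=o(1)$.

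We have only modified local potentials, so $\beta$ is closed. Schauder estimates at scale $\varrho$ give $\norm\beta\le CK\rho^{-\delta}\le\frac12\rho^{-2\delta}$. In the flat regions this uses the bound on $|v|$ and balls of radius comparable to $1+t$, which gives the weight $(1+t)^{-2}$.
\end{proof}

\subsection{Nonlinear iteration}

\begin{proof}[Proof of Thm.~\ref{thm:perturb}]
By \eqref{eq:expand}, we seek a fixed point of
\[
f\mapsto-\vartheta-E\mathcal Pf-\mathcal Q(\mathcal Pf).
\]
Lemma~\ref{lem:error} gives $\norm{E\beta}\le C\rho^b\norm\beta$. We have $\widetilde{\mathcal W}\le C\rho^{-n}$ and $\widetilde{\mathcal W}^2\le C\rho^{-n}\mathcal W$. On the cylinders of the drains, $\mathcal Q$ depends only on $\nabla\beta$. Hence, for $\norm{\beta_j}\ll\rho^n$,
\[
\norm{\mathcal Q(\beta_1)-\mathcal Q(\beta_2)}\le C\rho^{-n}(\norm{\beta_1}+\norm{\beta_2})\norm{\beta_1-\beta_2}.
\]
On the ball $\norm f\le\rho^{n+b-2\delta}$ our map therefore has Lipschitz constant $O(\rho^{b-6\delta})=o(1)$. It preserves this ball by Lemma~\ref{lem:error}. The fixed point gives $\beta=\mathcal Pf$ with $\norm\beta\le\rho^{n+b/2}$. Its graph is a special Lagrangian, smooth by elliptic regularity, and the stated bounds follow from this estimate. It is proper because the drains are locally finite and the displacement is bounded.
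\end{proof}

\subsection{Existence of partners}

To verify (H5), we need pieces with sufficiently many tangent planes. We obtain them from Thm.~\ref{thm:perturb} by induction on the dimension.

\begin{prop}\label{prop:partners}
Let $n\ge3$. There are $\kappa>0$ and finitely many pieces with marked points, such that every special plane has a $2\kappa$-partner of each sign among the tangent planes at the marked points.
\end{prop}

\begin{proof}
Let $(S_n)$ be the statement that, for every lattice in $\R^n$, the tangent planes of pieces are dense among special planes. The Gauss map of the curve in Lemma~\ref{lem:pants} has dense image, so $(S_2)$ holds.

We first show that $(S_{n-1})$ implies the proposition in dimension $n$. Let $P$ be special. Choose an orthonormal basis $e_j$ of $P$ with $\R^n=\bigoplus e^{i\alpha_j}\R e_j$ and $0\le\alpha_j<\pi$. Since $\hat\theta\notin\pi\Z$, we have $P\neq\R^n$, so we may assume $\alpha_1>0$. Take $\Phi$ diagonal with first eigenvalue $\alpha_1$ for the sign $+$, or $\pi-\alpha_1$ for the sign $-$. Choose its other eigenvalues positive, with total trace $\pi$. The resulting partner $Q$ contains a real vector $v\neq0$. After a small rotation and a rescaling of $v$, we may assume $v\in\Lambda$. Write $Q=\R v\oplus Q'$. By $(S_{n-1})$, the plane $Q'$ is approximated by tangent planes of pieces in the symplectic reduction of $X$ by the circle generated by $v$. Their circle-invariant preimages are pieces in $X$, with tangent planes approximating $Q$. We conclude by the openness of the partner condition and the compactness of the set of special planes.

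Next we show that the proposition in dimension $n$ implies $(S_n)$. Given a special plane $P$, use Lemma~\ref{lem:disc} to insert a disc of $P$ in a flat cylinder, with $|\vartheta|\le\epsilon/2$. Take $\lambda$ very small on the modified ball, and let it increase slowly to a constant. Use two half-cylinders as flat regions, and a finite set $\mathcal Z$. Thm.~\ref{thm:perturb} gives a connected special Lagrangian with a tangent plane within $\epsilon^{1/2}$ of $P$.

This Lagrangian is a piece. On the ends of the drains, the correction is a multiple of $ds$ plus an exponentially decaying exact form. On each of the other two ends it is $du$, with $\nabla u,\nabla^2u\to0$. The derivatives of $u$ in the torus directions have zero mean on cross-sections, and solve a linear elliptic equation whose coefficients tend to those of $\Delta$. So they decay exponentially. The equation then gives exponential decay of $\partial_s^2u$, and hence of $\nabla u$.
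\end{proof}

\subsection{Proof of the main theorem for $m\ge2$}

Fix the pieces of Prop.~\ref{prop:partners} and a small $\eta>0$. Apply Lemma~\ref{lem:route} to these pieces with $2C_0\eta$ in place of $\eta$, and then Prop.~\ref{prop:glue}. This gives finitely many patterns, whose drains verify the partner condition in (H5) at any point over $\mathcal N_{2C_0\eta}$, for large $T$. Thm.~\ref{thm:perturb} gives $c$ and $\epsilon_0$ depending on $\eta$. We now choose $\epsilon<\epsilon_0$ small, then $\ell_0=C_\eta|\log\epsilon|$, then $\ell$ large, and finally $T$ large. Constants written $C_\epsilon$ may depend on $\eta$, $\epsilon$ and $\ell$, but not on $T$.

Let $M$ be given by Prop.~\ref{prop:phase}. It lies over $\mathcal N_{2C_0\eta}$. Outside its bad part, which now includes all the modifications, (H1) and (H2) hold with a constant $\lambda=\lambda_*(\eta)$. On the bad part they hold with a smaller constant $\lambda$. We interpolate slowly between the two values, over a neighbourhood of the bad part whose width is independent of $\ell$ and $T$.

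We use two kinds of flat region. The first kind consists of the flat cylinders in the preglued drains, shortened to avoid this neighbourhood. The second kind consists of the sheets over the good $m$-faces of $\Gamma'$. We shrink each such face by moving its good facets inwards by $C\ell_0$, and by cutting off its other proper faces with half-spaces at bounded depth. The result is a convex polyhedron. By \eqref{eq:hoffman} and Lemma~\ref{lem:modify}(3), for large $\ell$ we can do this so that $\lambda=\lambda_*$ on it. This gives (H3).

Let $\mathcal Z$ be a maximal $D$-separated subset of the core. Along a good $(m-1)$-face $\tau$, the core is the product of $\tau$ with a compact cross-section. The cross-section consists of a fixed compact set and boundedly many cylinders of length $O(\ell_0)$. Since $\ell_0\le C_\eta D$, it is covered by $C_\eta$ balls of radius $D/4$. The rest of the core has volume at most $C_\epsilon S^{m-2}$ in $B_S$. So for $S\ge T$,
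\[
\#(\mathcal Z\cap B_S)\le C_\eta(S/D)^{m-1}+C_\epsilon S^{m-2}.
\]
By Lemma~\ref{lem:route}(3), a drain that meets $B_S$ is attached inside $B_{2C_0S}$. Hence the drains are locally finite, and Thm.~\ref{thm:perturb} produces a special Lagrangian $L$. The drains and necks of $L$ have total volume at most
\[
C_\eta D^{1-m}S^m+C_\epsilon S^{m-1}
\]
in $B_S$. Since $m\ge2$ and $D=c|\log\epsilon|$, we can choose $\epsilon$ so that $C_\eta D^{1-m}\le\eta$ and $\epsilon^{1/2}\le\eta$.

Apart from volume $C_\epsilon S^{m-1}$ in $B_S$, the Lagrangian $M$ consists of $k_1k_2w_\sigma$ standard sheets over each face $T\sigma$ of $T\Gamma$. Put $k=k_1k_2N^{n-m}$, which is independent of $\eta$ and $T$. These sheets cover the face model $kw_\sigma$ times. The face model has volume $\vol(T_\sigma)/\sin^m\phi$ per unit volume of $T\sigma$. In $L$ the sheets are moved by at most $1$ and tilted by at most $\eta$.

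Thus for all $T\ge T(\eta)$ we have the following.
\begin{itemize}
\item $\pi(L)\subset\mathcal N_{C\eta}$, and every point of $T\Gamma$ is within $C_\epsilon\le\eta T$ of $\pi(L)$.
\item For every $S\ge T$, the part of $L$ in $B_S$ consists of these perturbed sheets and a remainder of volume at most $2\eta S^m$. The omitted portions of the sheets have volume at most $\eta S^m$.
\end{itemize}
Let $\eta=\eta(T)$ tend to zero so slowly that $T\ge T(\eta)$, and put $L_T=L$. The first item gives assertion (1) of Thm.~\ref{thm:main}. The second gives (2) and (3), since $\pi_T^*\varphi=O(T^{-m})$. \qed

\end{document}
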